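\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title[Two-generator hyperbolic 3-manifolds]
{Two-generator hyperbolic 3-manifolds have Heegaard genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K32, 57K10; Secondary 57M05, 57M12}

\begin{abstract}
We prove that an orientable hyperbolic $3$-manifold of finite volume
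whose fundamental group is generated by two elements has Heegaard genus two.
In particular, every two-generator hyperbolic knot has tunnel number one.
We deduce this from a theorem on arbitrary links in $S^3$:
the bridge number equals the least number of meridians
that generate the $\pi$-orbifold group.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complete orientable hyperbolic $3$-manifold of finite volume
whose fundamental group is generated by two elements.
The best understood examples are the hyperbolic $2$-bridge link complements.
Their groups have two-generator presentations in which the relator
is a simple loop on a bridge sphere, and Lee and Sakuma
\cite{LS0,LS1} used these presentations to study
the homotopy classes of all simple loops on that sphere.
More examples are obtained by attaching $2$-handles
along simple loops on a handlebody of genus two.
Our purpose is to show that $M$ always has a Heegaard splitting of genus two.
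Thus, when $M$ is closed or has one cusp,
this construction accounts for every example.

For general $3$-manifolds the statement is false.
Boileau and Zieschang \cite{BZie} found Seifert manifolds
of rank two and genus three,
and Boileau and Weidmann \cite{BW} analyzed the toroidal manifolds of rank two.
Li \cite{Li} showed that rank and genus can also differ for hyperbolic manifolds,
leaving the case of rank two open.
For knot exteriors this case is a conjecture of Scharlemann \cite{Scharlemann},
which Bleiler \cite{Bleiler} verified for cable knots.
In the hyperbolic setting, positive results have required additional hypotheses.
If both generators are parabolic, then $M$ is a $2$-bridge link complement
by Adams \cite{Adams}; see \cite{AOPSY} for groups with torsion.
An unpublished theorem of Agol, described in \cite{Souto},
gives genus two for all but finitely many closed $M$
with a given lower bound on the injectivity radius,
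and Biringer and Souto \cite{BS} bound the genus
in terms of the rank and the injectivity radius.

We use hyperbolic geometry to pass to a closed manifold
and to obtain the involution which inverts the two generators.
The problem then becomes the case $n=3$ of the following statement:
a link whose $\pi$-orbifold group is generated by $n$ meridians
has bridge number at most $n$.
The case $n=2$ is due to Boileau and Zimmermann \cite{BZim},
who used the orbifold theorem.
We prove the statement for every $n$.

The tool is cut and paste on singular spheres in general position.
We record the fact that the meridians generate as a statement about folding,
in the sense of Stallings \cite{Stallings}.
The resulting closure operation is a version of the ``zipping'' of
Po\'enaru \cite{Poenaru}.
Our basic move is the diamond move of combinatorial group theory \cite{CH},
which slides a branch point along a double curve (compare \cite{Gabai}),
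and the way in which we finally assemble a $3$-sphere
resembles the local constructions of Durhuus and Jonsson \cite{DJ}.
The main point is that the moves preserve the closure,
so that we may minimize the number of crossings without losing it.
In a minimal position all the folding can be carried out inside a $3$-sphere.

The plan is as follows.
Section~\ref{sec:main} states the two main theorems
and derives the first from the second.
Section~\ref{sec:prelim} introduces systems of singular spheres and the moves.
Section~\ref{sec:structure} proves a structure theorem for the folded complex
(Theorem~\ref{thm:structure}).
In Section~\ref{sec:proof} we build a system of spheres from a generating set,
complete the proof, and comment on the scope of the method.

\section{Main result}\label{sec:main}

The \emph{Heegaard genus} of a compact orientable $3$-manifold
is the least genus of a closed surface which divides it into two compression bodies.
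Boundary components may lie on either side.
For a hyperbolic manifold of finite volume,
we apply this definition after removing the cusps.
A nontrivial knot has \emph{tunnel number one}
precisely when its exterior has Heegaard genus two.
A genus two splitting in which one side is a handlebody
provides two generators of the fundamental group.
We are concerned with the converse.

\begin{question}
Does every two-generator hyperbolic $3$-manifold
have a Heegaard splitting of genus two?
\end{question}

\begin{maintheorem}\label{main:genus}
Let $M$ be a complete orientable hyperbolic $3$-manifold of finite volume.
If $\pi_1(M)$ is generated by two elements, then $M$ has Heegaard genus two.
If moreover $M$ is closed, then it is the double cover of $S^3$
branched over a $3$-bridge link.
\end{maintheorem}

\begin{corollary}
The group of a hyperbolic knot is generated by two elements
if and only if the knot has tunnel number one.
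In that case it has a two-generator one-relator presentation
whose relator is a simple loop on the boundary of a genus two handlebody.
\end{corollary}

\begin{corollary}
For closed orientable hyperbolic $3$-manifolds of Heegaard genus at most three,
the rank of the fundamental group equals the Heegaard genus.
\end{corollary}

We next state the theorem which we shall actually prove.
A \emph{trivial tangle} is a ball together with a possibly empty family of
disjoint arcs which are simultaneously parallel into its boundary.
The \emph{bridge number} $b(L)$ of a link $L\subset S^3$ is the least $n$
such that $(S^3,L)$ is the union of two trivial tangles with $n$ arcs each.
The \emph{$\pi$-orbifold group} $O(L)$ is the quotient of $\pi_1(S^3-L)$
by the normal closure of the squares of the meridians.
By a \emph{meridian} of $O(L)$ we mean any conjugate of the image of a meridian of $L$.

\begin{maintheorem}\label{main:bridge}
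For every link $L$ in $S^3$, the least number of meridians
which generate $O(L)$ is equal to $b(L)$.
\end{maintheorem}

The link group itself is generated by $b(L)$ meridians,
so only one inequality needs proof.
The theorem implies the corresponding equality for $\pi_1(S^3-L)$,
asked for by Cappell and Shaneson \cite[Problem~1.11]{Kirby}.
That equality would not suffice here,
because the meridians which we obtain are only known to generate the quotient $O(L)$.

To treat cusps we use the following result of Moriah and Rubinstein \cite{MR},
in the form given by Futer and Purcell \cite[Theorem~1.1]{FP}.
Lengths of slopes are measured on fixed disjoint cusp tori.

\begin{theorem}\label{thm:filling}
For a cusped orientable hyperbolic $3$-manifold $M$ of finite volume
and an integer $g\ge 2$, there is a constant $c$ with the following property.
Fill every cusp along a slope $s$ such that $s$,
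and every slope meeting $s$ once, is longer than $c$.
Then every Heegaard surface of genus $g$ in the filled manifold
is isotopic to a Heegaard surface of $M$.
\end{theorem}

\begin{proof}[Proof of Main Theorem~\ref{main:genus},
assuming Main Theorem~\ref{main:bridge}]
A hyperbolic manifold of finite volume has genus at least two.
Suppose first that $M=\HH^3/\Gamma$ is closed, with $\Gamma=\langle a,b\rangle$.
Since $a$ and $b$ have no common fixed point at infinity,
the half-turn $j$ about the common perpendicular of their axes
conjugates each of them to its inverse.
This observation is due to J{\o}rgensen; see \cite[Section~5.4]{Thurston}.
As $\Gamma$ is torsion free, it has index two in
$\Gamma^*=\langle\Gamma,j\rangle$,
and $\Gamma^*$ is generated by the three half-turns $j$, $ja$ and $jb$.

The quotient $\HH^3/\Gamma^*$ is a closed $3$-manifold,
and $M$ is its double cover branched over a link $L$.
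The quotient is simply connected,
because $\Gamma^*$ is generated by elements with fixed points \cite{Armstrong}.
So it is $S^3$ by Perelman's theorem \cite{MT}.
Now $\Gamma^*=O(L)$, and its half-turns are the meridians.
Hence $b(L)\le 3$.
A minimal bridge sphere lifts to a Heegaard surface of $M$ of genus $b(L)-1$.
It follows that $b(L)=3$ and that $M$ has genus two.

Suppose next that $M$ has cusps.
On each cusp, the slopes excluded by Theorem~\ref{thm:filling} for $g=2$
lie in a finite set and on finitely many lines of the homology lattice.
So there are arbitrarily long slopes which are not excluded.
By Thurston's Dehn surgery theorem \cite{Thurston},
we can choose them so that the filled manifold is closed and hyperbolic.
Its fundamental group is generated by two elements, so it has genus two.
By Theorem~\ref{thm:filling}, so does $M$.
\end{proof}

The proof of Main Theorem~\ref{main:bridge} uses one more known result:
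tying a local knot in a link does not decrease the bridge number.
This follows from the formula $b(L\#K)=b(L)+b(K)-1$
of Schubert \cite{Schubert}; see \cite{Doll} for links.

\section{Preliminaries}\label{sec:prelim}

Fix a link $L$ in the oriented $3$-sphere.

\subsection{Systems of spheres}

\begin{definition}\label{def:system}
A \emph{system of spheres} is a smooth map from a finite disjoint union of
$2$-spheres to $S^3$ which is in general position in the following sense.
Near each point of its image $X$, it consists of one embedded disk,
or of two or three disks crossing transversely, or of a Whitney umbrella.
An umbrella is topologically the cone on a figure eight curve in a small sphere.
Moreover, $L$ meets $X$ only in points of the following two kinds.
\begin{enumerate}[\indent\rm (i)]
\item A \emph{puncture} is a point where $L$ crosses a single sheet transversely.
\item A \emph{pin} is the cone point of an umbrella at which $L$ is the cone
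on two points, one in each lobe of the figure eight.
\end{enumerate}
\end{definition}

\begin{convention}\label{conv}
We regard the singular set of $X$ as a graph.
Its \emph{vertices} are the triple points, the cone points of the umbrellas,
and enough further points that every \emph{edge} has two distinct ends,
at most one of which is a pin.
A vertex which is not a pin is \emph{free}.
A \emph{double curve} is a maximal chain of edges
going straight through the vertices.
We triangulate $X$ and perform all later constructions piecewise linearly.
\end{convention}

Four half-sheets of $X$, called \emph{wings}, meet along each edge.
They are cyclically ordered and are separated by four \emph{sectors}.
If $S_v$ is a small sphere about a vertex $v$,
then $X\cap S_v$ is a four-valent graph in $S_v$.
We call its vertices \emph{nodes}.
There is one node for each edge at $v$.

\subsection{States and closures}

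A \emph{state} $\sigma$ is a choice, at every edge,
of one of the three ways of dividing the four wings into two pairs.
The pairing of opposite wings is called a \emph{crossing},
and the other two are called \emph{touchings}.
A state joins the arcs of each graph $X\cap S_v$ into closed curves,
which we call the \emph{circuits} at $v$.

Cut $X$ along its singular set and glue the wings in pairs according to $\sigma$.
We obtain a closed surface $F(\sigma)$ with a map to $X$.
It has one point over $v$ for each circuit at $v$,
and a neighborhood of that point is the cone on the circuit.
Each edge $e$ is covered by two arcs of $F(\sigma)$, the \emph{strands} of $e$.
They have a common endpoint over $v$ if and only if
a single circuit at $v$ passes twice through the node of $e$.
The state $\sigma_0$ in which every edge is a crossing
gives back the original union of spheres.

For a set $A$ of edges, let $Z(\sigma,A)$ be the space obtained from $F(\sigma)$
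by identifying the two strands of each edge in $A$, endpoints included.
It maps naturally to $X$.
Since all four wings of an edge in $A$ are glued together,
\begin{equation}\label{eq:indep}
\text{$Z(\sigma,A)$ depends only on the pairings at the edges outside $A$.}
\end{equation}
We say that $A$ is \emph{closed} for $\sigma$ if it contains every edge
whose two strands have, in $Z(\sigma,A)$, a common endpoint
lying over a \emph{free} vertex.
An intersection of closed sets is closed.

\begin{definition}\label{def:tree}
A \emph{tree of spheres} is a pair $(\sigma,B)$,
consisting of a state and a set of edges, such that the following hold.
\begin{enumerate}[\indent\rm (i)]
\item Every component of $F(\sigma)$ is a sphere.
\item The graph whose vertices are these components,
and in which each $e\in B$ joins the components containing its two strands,
is a tree.
\item A pin has only one circuit, unless its edge belongs to $B$.
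\end{enumerate}
The \emph{closure} of $(\sigma,B)$ is the smallest set of edges
which contains $B$ and is closed for $\sigma$.
\end{definition}

\subsection{Splitting and joining}

Let $(\sigma,B)$ be a tree of spheres.
We define two moves, each of which changes the pairing at one edge $e$
and produces a pair $(\sigma',B')$.

\smallskip
\noindent\emph{Splitting.}
Let $v$ and $w$ be the ends of $e$.
Suppose that $v$ is free and that one circuit at $v$
passes twice through the node of $e$.
Exactly one of the other two pairings cuts this circuit into two circuits,
and we give $e$ that pairing.
The strands of $e$ in $F(\sigma)$ form an arc or a circle,
according as their endpoints over $w$ are distinct or equal.
Put $B'=B$ in the first case and $B'=B\cup\{e\}$ in the second.

\smallskip
\noindent\emph{Joining.}
Suppose that $e\in B$.
Give $e$ a touching which differs from its present pairing,
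and put $B'=B-\{e\}$.

\begin{lemma}\label{lem:moves}
After either move, $(\sigma',B')$ is a tree of spheres
with the same closure as $(\sigma,B)$, and $e$ belongs to this closure.
\end{lemma}

\begin{proof}
Consider a splitting.
Both strands of $e$ lie in one sphere $P$, so $e\notin B$.

Suppose that they form an arc.
Then $w$ has at least two circuits, so it is free by
Definition~\ref{def:tree}(iii).
Cutting $P$ along the arc gives a disk bounded by a quadrilateral,
whose corners lie alternately over $v$ and $w$.
The old pairing glues the two sides at each corner over $w$,
and the new one glues the two sides at each corner over $v$.
The result is again a sphere,
and the new strands have a common endpoint over $w$.

Suppose that they form a circle.
It divides $P$ into two disks,
and the new pairing closes up each disk to a sphere.
The two spheres contain one strand of $e$ each.
So adding $e$ to $B$ preserves (ii), and it also ensures (iii).

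In a joining, the strands of $e$ lie in different spheres.
Cutting these along the strands gives two disks,
and either of the other pairings glues the two disks to each other.
Thus one edge of the tree is contracted.
The new strands have common endpoints over both ends of $e$, so (iii) is preserved.

In every case, both before and after the move,
either $e$ lies in the distinguished set
or its strands have a common endpoint over a free vertex.
(For a joining we use Convention~\ref{conv}.)
Hence $e$ belongs to both closures.
By \eqref{eq:indep}, a set containing $e$ is closed for $\sigma$
if and only if it is closed for $\sigma'$.
Since $B\cup\{e\}=B'\cup\{e\}$, the closures coincide.
\end{proof}

A tree of spheres is \emph{minimal} if no sequence of moves
leads from it to one with fewer crossings.
A move which does not increase the number of crossings preserves minimality.

\begin{lemma}\label{lem:minimal}
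{\rm (1)} Every tree of spheres can be changed by moves
into a minimal one with $B=\emptyset$.

{\rm (2)} In a minimal tree of spheres, no circuit at a free vertex
passes twice through the node of a crossing.
\end{lemma}

\begin{proof}
(1) Among all trees of spheres which can be reached by moves,
take one with the fewest crossings.
Then apply a joining to each edge of $B$.
A joining creates no crossing.

(2) Otherwise a splitting would turn this crossing into a touching.
\end{proof}

\section{The structure of the folded complex}\label{sec:structure}

This section is devoted to the following theorem.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Consider a system of spheres with $2n>0$ punctures.
Let $(\sigma_0,B_0)$ be a tree of spheres with closure $C$,
and put $Z=Z(\sigma_0,C)$.
Then there are a $3$-sphere $Y\supset Z$ and a link $L'\subset Y$
with the following properties.
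\begin{enumerate}[\indent\rm (1)]
\item $b(L')\le n$.
\item Let $K\subset Z$ be a compact subpolyhedron which maps injectively to $X$
and whose image contains no pin.
Then this map extends to a homeomorphism from a neighborhood of $K$ in $Y$
onto a neighborhood of its image in $S^3$, under which $L'$ corresponds to $L$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:minimal}, we can move $(\sigma_0,B_0)$
to a minimal tree of spheres $(\sigma,\emptyset)$.
By Lemma~\ref{lem:moves} its closure is $C$,
and $\sigma$ agrees with $\sigma_0$ outside $C$.
Hence $Z=Z(\sigma,C)$ by \eqref{eq:indep}.
We write $Z(A)$ for $Z(\sigma,A)$.

The surface $F(\sigma)$ is a single sphere.
Orient it.
Then every sheet of $X$, away from the singular set,
has a \emph{front} side and a \emph{back} side in $S^3$,
and these match across every strand.
Call an edge \emph{alternating} if each of its sectors lies
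either in front of both adjacent wings or behind both.
Front and back sectors then alternate around the edge.
Its two touchings are the \emph{front pairing},
which pairs the wings bounding each front sector,
and the \emph{back pairing}, which is defined likewise.

For a set $A$ of alternating edges, let $\sigma_A^+$ (resp., $\sigma_A^-$)
be the state which has the front (resp., back) pairing on $A$
and agrees with $\sigma$ elsewhere.
We call $A$ \emph{good} if $A\subset C$ and each of $\sigma_A^+$ and $\sigma_A^-$,
together with a suitable set of edges, is a minimal tree of spheres.
The empty set is good.

\medskip
\noindent{\bf Claim 1.}
{\it Let $A$ be good, and let $z\in Z(A)$ lie over a free vertex $v$.
Suppose that both strands of an edge $e\notin A$ end at $z$.
Then $e$ is alternating and $\sigma$ has a touching at $e$.
If this is the back pairing, then one circuit of $\sigma_A^+$ at $v$
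passes twice through the node of $e$, and the front pairing cuts it into two.
The same holds with front and back interchanged
and $\sigma_A^-$ in place of $\sigma_A^+$.}

\begin{proof}[Proof of Claim 1]
Let $\Lambda$ be the link of $z$ in $Z(A)$.
It is a connected graph, made of circuits of $\sigma$
which are joined at the nodes of edges in $A$.
It maps to $S_v$.
If $\Lambda$ passes twice through the node of a touching not in $A$,
pull the two passages slightly apart.
The map $\Lambda\to S_v$ is then a local embedding,
and its only double points are nodes of crossings.
Extend it to an immersion $R\to S_v$ of a thin compact surface $R$
which is a regular neighborhood of $\Lambda$.

A boundary component of $R$ runs along the front of $\Lambda$
or along its back.
Away from the nodes of $A$ it follows $\sigma$,
and at such a node it turns inside a sector.
So the boundary components of $R$ run parallel to
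those circuits of $\sigma_A^+$ and of $\sigma_A^-$ which lie in $\Lambda$.
By Lemma~\ref{lem:minimal}(2), none of these circuits
passes twice through the node of a crossing.
Therefore each boundary component of $R$ is mapped
to a simple closed curve in $S_v$.

Such a curve bounds a disk on each side.
Attach to $R$, along each boundary component,
the disk on the side away from the adjacent collar of $R$.
We obtain a closed connected surface $\Sigma_z$
and a local homeomorphism $\Sigma_z\to S_v$.
This is a covering of a sphere, and hence a homeomorphism.
In particular $R$ is embedded in $S_v$,
and its complementary regions are disks,
one for each of the circuits just described.

It follows that $e$ is not a crossing.
A short arc across the gap between the two passages through the node of $e$
lies in a single complementary disk.
Say that this disk belongs to a circuit of $\sigma_A^+$.
Then this circuit contains both passages, and both have their fronts toward the gap.
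Thus $e$ is alternating, and $\sigma$ has the back pairing at $e$.
Changing to the front pairing cuts the disk along the short arc,
and so it cuts the circuit into two.
The other case is symmetric.
\end{proof}

\noindent{\bf Claim 2.}
{\it If $A$ is good and $A\ne C$, then there is an edge $e\notin A$
such that $A'=A\cup\{e\}$ is good and, up to interchanging $+$ and $-$,
the following hold.
\begin{enumerate}[\indent\rm (a)]
\item $\sigma_{A'}^-=\sigma_A^-$,
and $\sigma_{A'}^+$ is obtained from $\sigma_A^+$ by a splitting at $e$.
\item The arc or circle formed by the strands of $e$ in $F(\sigma_A^+)$
maps injectively to $Z(A)$.
\end{enumerate}}

\begin{proof}[Proof of Claim 2]
Since $C$ is the smallest closed set, $A$ is not closed.
So the strands of some edge $e\notin A$
have a common endpoint in $Z(A)$ over a free vertex $v$.
As $C$ is closed and contains $A$, we have $e\in C$.
By Claim~1 and symmetry, we may assume that $e$ is alternating
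and that $\sigma$ has the back pairing at $e$.
Claim~1 then gives (a).
The splitting replaces a touching by a touching, so it preserves minimality.
Hence $A'$ is good.

Let $w$ be the other end of $e$.
For (b), we must show that if the strands have a common endpoint over $w$ in $Z(A)$,
then they have one in $F(\sigma_A^+)$.
If $w$ is free, this is Claim~1 applied at $w$.
If $w$ is a pin, then $e$ is its only edge.
So $\sigma_A^+$ has the same circuits at $w$ as $\sigma$,
and there is only one by Definition~\ref{def:tree}(iii).
\end{proof}

Fix a chain of good sets from $\emptyset$ to $C$
in which each step is as in Claim~2.
For $A$ in this chain, both $F(\sigma_A^+)$ and $F(\sigma_A^-)$
are unions of spheres, and they map to $Z(A)$ by \eqref{eq:indep}.
Let $Y(A)$ be the space obtained from $Z(A)$
by attaching a $3$-ball along each component of
$F(\sigma_A^+)\sqcup F(\sigma_A^-)$.

\medskip
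\noindent{\bf Claim 3.}
{\it Each $Y(A)$ is a $3$-sphere.}

\begin{proof}[Proof of Claim 3]
The space $Y(\emptyset)$ is the union of two balls along $F(\sigma)$.
Consider a step from $A$ to $A'=A\cup\{e\}$ as in Claim~2.
Let $V$ be the ball attached along the component of $F(\sigma_A^+)$
which contains the strands $e'$ and $e''$ of $e$.
Choose a disk $\Delta\subset V$ with $\Delta\cap\partial V=e'\cup e''$.
If $e'\cup e''$ is an arc, then $\Delta$ is a triangle
whose third side runs through the interior of $V$.
If it is a circle, then $\Delta$ is a bigon which divides $V$ into two balls.
Fill $\Delta$ with parallel segments joining corresponding points of $e'$ and $e''$.
By Claim~2(b), $\Delta$ is embedded in $Y(A)$.

Squeeze $\Delta$ onto an arc by collapsing each segment to a point.
This turns $Z(A)$ into $Z(A')$.
To see its effect on $V$, first cut $V$ open along $\Delta$.
We get one or two balls, with two copies of $\Delta$ in the boundary.
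Squeezing these copies gives one or two balls again,
and it pairs the two wings on each side of $e'\cup e''$.
This is exactly the splitting of $\partial V$ at $e$.
So the quotient space is $Y(A')$.
On the other hand, squeezing a polyhedral disk in a $3$-sphere in this way
carries a regular neighborhood of the disk onto a ball,
and is a homeomorphism elsewhere.
Hence $Y(A')$ is a $3$-sphere.
\end{proof}

Put $Y=Y(C)$.
We now construct the link $L'$.
Call a point of $F(\sigma_A^+)\sqcup F(\sigma_A^-)$ \emph{marked}
if it lies over a puncture,
or if it lies over a pin and its circuit is a single lobe of the figure eight.
Each puncture carries two marked points, one on each side.
A pin carries none until its edge $e$ is added to $A$.
At that step the strands of $e$ form a circle,
and the splitting creates two marked points over the pin,
one on each of the two new spheres.
Thus the marked points are identified in pairs in $Y(A)$.

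Each component of $F(\sigma_A^\pm)$ has an even number of marked points.
Indeed, its image in $S^3$ meets $L$ only at punctures and pins.
A small loop around a marked point has linking number $\pm1$ with $L$.
A small loop around an unmarked point over a pin runs along both lobes,
so it has even linking number.
The sum of all these loops is null-homologous in $S^3-L$,
which gives the assertion.

We can therefore choose, in each ball of $Y(C)$,
a trivial tangle whose endpoints are the marked points.
Let $L'\subset Y$ be the union of these tangles.

\medskip
\noindent{\bf Claim 4.}
{\it For each $A$ in the chain, there is a link $L_A\subset Y(A)$ such that
$(Y(A),L_A)\cong(Y,L')$ and $L_A$ is a union of trivial tangles,
one in each ball, whose endpoints are the marked points.}

\begin{proof}[Proof of Claim 4]
We go backward along the chain, starting from $L_C=L'$,
and use the notation of the proof of Claim~3.
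The preimage of $L_{A'}$ under the squeezing is a link in $Y(A)$.
It misses $\Delta$ unless an end of $e$ is a pin.
In that case $\Delta$ is a bigon,
and the link passes through its corner over the pin,
from one side of $\Delta$ in $V$ to the other.
A regular neighborhood of $\Delta$ and its image
meet the respective links in at most one unknotted arc.
So the two links have the same type.
Define $L_A$ to be the preimage,
pushed slightly from the corner into the interior of $\Delta$ in the case of a pin.

Only the tangle in $V$ needs to be checked.
If $\Delta$ is a triangle, it is homeomorphic to the tangle
in the corresponding ball of $Y(A')$.
If $\Delta$ is a bigon, it is obtained by gluing two trivial tangles
along boundary disks which contain no endpoint, or one endpoint each.
Such a tangle is trivial.
Indeed, the disks which make the arcs boundary parallel
can be chosen to miss the gluing disks,
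apart from one radius at each of the glued endpoints,
and these two radii can be matched.
\end{proof}

For $A=\emptyset$, the only marked points are those over the $2n$ punctures.
So Claim~4 shows that $F(\sigma)$ is a bridge sphere for $L_\emptyset$
with $n$ arcs on each side.
This proves (1).

To prove (2), we extend the map $Z\to X$ to a local homeomorphism into $S^3$,
defined on a neighborhood in $Y$ of the complement in $Z$ of the points over pins.
Let $z\in Z$ lie over a free vertex $v$.
Its link in $Y$ is the graph $\Lambda$ with a disk attached along each circuit
of $\sigma_C^+$ and $\sigma_C^-$ in $\Lambda$.
This is the surface $\Sigma_z$ constructed in the proof of Claim~1,
and that construction did not use the edge $e$.
Since $C$ is closed, no passages have to be pulled apart.
So the homeomorphism $\Sigma_z\to S_v$ extends the natural map on $\Lambda$,
and we extend it over a neighborhood of $z$ by coning.
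Along an edge of $C$, the space $Y$ consists of four sectors,
bounded by the same pairs of wings as the sectors in $S^3$.
We map them to those sectors.
At all remaining points $Z$ is a surface with a front collar and a back collar in $Y$,
and we map these to the front and the back in $S^3$.
At the punctures we may take $L'$ and $L$ to be fibers of the collars.
This gives the required local homeomorphism.
Being injective on the compact set $K$, it is injective on a neighborhood of $K$.
\end{proof}

\section{Proof of Main Theorem~\ref{main:bridge}}\label{sec:proof}

Suppose that $G=O(L)$ is generated by meridians $m_1,\dots,m_n$.
We show that $b(L)\le n$.
The abelianization of $G$ is a vector space over $\ZZ/2\ZZ$
with one basis element for each component of $L$.
So every component carries at least one of the $m_i$.

Let $W$ be the universal cover of the double cover of $S^3$ branched over $L$.
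The group $G$ acts on $W$ with quotient map $q:W\to S^3$.
The meridians act as half-turns, and we call the components of $q^{-1}(L)$
the \emph{axes}.

\begin{lemma}\label{lem:general}
Given a system of spheres and a smooth map $h:S^2\to W$,
there is an arbitrarily $C^1$-small perturbation of $h$
such that adding $q\circ h$ gives a system of spheres with no new punctures.
\end{lemma}

\begin{proof}
Make $h$ transverse to the axes.
Arrange that the intersection points have distinct images in $L$,
that these images lie on no other sheet,
and that $h$ is an immersion at these points with tangent plane
not invariant under the half-turn.
Near such a point, use coordinates $(\zeta,t)\in\CC\times\RR$
in which $q(\zeta,t)=(\zeta^2,t)$.
Then $h$ is a graph $t=\phi(\zeta)$ with $d\phi(0)\ne0$,
and $q\circ h$ is the Whitney umbrella $\zeta\mapsto(\zeta^2,\phi(\zeta))$.
Each loop of its figure eight winds once around $L$, so the point is a pin.
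Away from the axes $q$ is a local diffeomorphism,
and ordinary general position applies.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:bridge}]
We construct a system of spheres in three steps
and then apply Theorem~\ref{thm:structure}.

\medskip
\noindent{\bf Step 1.} {\it Spheres which carry the topology of $(S^3,L)$.}
\medskip

In a tubular neighborhood of $L$, choose $n$ disjoint thickened meridian disks,
the $i$-th of them on the component which carries $m_i$.
Take a handle decomposition of the exterior of $L$,
and then add these $n$ thickened disks as $2$-handles.
The union of the boundaries of all the handles is a connected polyhedron.
It cuts $S^3$ into balls, each of which misses $L$
or meets it in one unknotted arc.

Enlarge each handle slightly across its attaching region, into the earlier handles,
so that the boundaries become smooth embedded spheres in general position.
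Their union contains an isotopic copy $K$ of the above polyhedron,
formed by the part of each sphere outside the interiors of the earlier balls.
Number the spheres $P_1,\dots,P_r$ so that, for $i\le n$,
the sphere $P_i$ comes from the $i$-th thickened disk.
The first $n$ spheres have two punctures each, and the others miss $L$.

\medskip
\noindent{\bf Step 2.} {\it A sphere which records the generators.}
\medskip

Each $q^{-1}(P_i)$ is a disjoint union of embedded spheres,
permuted transitively by $G$.
For $i\le n$, their stabilizers are the conjugates of $\langle m_i\rangle$.
Choose a component $\tilde P_i$ for every $i$,
in such a way that $m_i\tilde P_i=\tilde P_i$ for $i\le n$.
Let $\tilde P_0\subset W$ be an embedded sphere which meets every $\tilde P_i$
transversely and in a nonempty set,
for instance the boundary of a thin neighborhood of a suitable tree.
Add its projection $P_0$ to the system by Lemma~\ref{lem:general}.
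For each $i\ge1$, \emph{select} one curve of $\tilde P_0\cap\tilde P_i$.
We also call its translates, and the double curve to which it projects, selected.

Any two of the spheres $g\tilde P_i$ ($g\in G$, $0\le i\le r$)
are joined by a chain of such spheres
in which consecutive members meet along a selected curve.
Indeed, $g\tilde P_i$ is joined in this way to $g\tilde P_0$.
For $i\le n$ it is also joined to $gm_i\tilde P_0$,
and the $m_i$ generate $G$.

\medskip
\noindent{\bf Step 3.} {\it Spheres which record the relations.}
\medskip

Let $d$ be a curve of intersection of two of $P_1,\dots,P_r$,
and let $p\in W$ lie over a generic point of $d$.
By Step~2, there is a chain $\Sigma_1,\dots,\Sigma_k$
which begins and ends with the two spheres through $p$.
For $0<j<k$, choose a generic point $p_j$ on a selected curve of
$\Sigma_j\cap\Sigma_{j+1}$, and put $p_0=p_k=p$.
At each $p_j$ take a small disk transverse to the curve of intersection.
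Join $p_{j-1}$ to $p_j$ by a smooth arc $c_j\subset\Sigma_j$
which misses the axes and which begins and ends inside these disks.

Connect the small disks by narrow bands along the $c_j$,
the $j$-th band being transverse to $\Sigma_j$.
The result is an immersed annulus or M\"obius band
with core $c_1\cup\dots\cup c_k$.
We may assume that it is an annulus.
To see this, orient the $j$-th band by the direction of $c_j$
and a fixed normal direction of $\Sigma_j$.
If we reroute $c_k$ in $\Sigma_k$ so that it arrives at $p$
from the opposite side of $\Sigma_1$,
then the orientation which the last band induces on the disk at $p$ is reversed,
and all the other induced orientations are unchanged.

Since $W$ is simply connected, the annulus extends to a smooth map of a sphere to $W$.
Add its projection $R_d$ to the system by Lemma~\ref{lem:general}.
The transverse intersections along the $c_j$,
and the triple points at the $p_j$, survive the small perturbation.
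We keep the same names for them.
Select the double curve which contains $q(c_1)$.
Do this for each of the finitely many curves $d$.

\medskip
\noindent{\bf Step 4.} {\it The closure.}
\medskip

The system now consists of $P_0,\dots,P_r$ and the $R_d$,
and it has exactly $2n$ punctures.
Let $B_0$ consist of one edge from each selected double curve.
These edges join $P_0$ to each of $P_1,\dots,P_r$,
and they join each $R_d$ to one $P_i$.
So $(\sigma_0,B_0)$ is a tree of spheres.
Let $C$ be its closure.
The circuits of $\sigma_0$ at a vertex correspond to the sheets through it.
Hence the definition of a closed set gives the following rules.
\begin{enumerate}[\indent\rm (i)]
\item If $C$ contains one edge of a double curve, then it contains the whole curve.
\item If $C$ contains two of the three branches of double curves
through a triple point, then it contains the third.
\end{enumerate}

By (i), $C$ contains all selected double curves.
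Fix $d$, and use the notation of Step~3.
Then $C$ contains the double curve along $q(c_1)$.
If it contains the double curve along $q(c_j)$ for some $j<k$,
then it contains the one along $q(c_{j+1})$, by (ii) at $q(p_j)$.
So it contains those along $q(c_1)$ and $q(c_k)$,
and (ii) at $q(p)$ shows that it contains $d$.

Thus any two points of $P_1\sqcup\dots\sqcup P_r$ with the same image in $S^3$
are identified in $Z=Z(\sigma_0,C)$.
In particular, $Z$ contains a copy of $K$ which maps homeomorphically onto $K$.
There is no pin on $K$.

\medskip
\noindent{\bf Step 5.} {\it Comparison of the two links.}
\medskip

Let $(Y,L')$ be given by Theorem~\ref{thm:structure}.
A small regular neighborhood $N$ of $K$ in $S^3$
embeds in $Y$ so that $L\cap N=L'\cap N$.
By Step~1, $N$ is the complement in $S^3$ of finitely many disjoint balls,
each of which misses $L$ or meets it in one unknotted arc.
By Alexander's theorem, the complement of $N$ in $Y$ is also a union of balls,
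one for each component of $\partial N$.
Discard the components of $L'$ which lie inside these balls,
and call the remaining link $L''$.
Then $L''$ is obtained from $L$ by replacing some unknotted arcs in balls
by other arcs, that is, by tying local knots.
Discarding components does not increase the bridge number,
and tying local knots does not decrease it.
Hence
\[
b(L)\le b(L'')\le b(L')\le n. \qedhere
\]
\end{proof}

\begin{remark}
(1) It is essential that the surfaces are spheres.
A circle formed by two strands then separates,
so that a splitting followed by a joining removes a crossing
and leaves an orientable surface.
For a non-separating circle on a surface of higher genus,
the same operation produces a one-sided surface,
and the distinction between front and back is lost.
This is why the argument does not prove that rank equals genus in general,
which is false \cite{BZie,Li}.
In rank two, the involution allows us to work with spheres.

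(2) Sections~\ref{sec:prelim}--\ref{sec:proof} use no geometrization,
and the reader should be aware of how much they contain.
If $L$ is taken to be empty and $S^3=W$ is replaced by a closed simply connected
$3$-manifold, the same argument embeds that manifold, minus some balls, in a $3$-sphere.
It therefore yields the Poincar\'e conjecture as well.
We have nevertheless quoted Perelman's theorem in Section~\ref{sec:main}.

(3) Main Theorem~\ref{main:genus} does not assert that the given generating pair
comes from a Heegaard splitting.
That would be false, since hyperbolic $2$-bridge knot groups
have infinitely many Nielsen classes of generating pairs \cite{HW}.
For closed $M$, the proof does show that the involution determined by any
generating pair is the hyperelliptic involution of a genus two splitting.
We make no claim about Scharlemann's conjecture for satellite knots,
nor about two-generator Kleinian groups with torsion.
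\end{remark}

\end{document}
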